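\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Hypothesis}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{A comparison principle for the KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if two distinct bounded smooth solutions of the KdV equation satisfy
$u\le v$ initially, then $\int_x^\infty(v-u)>0$ for every $x$ at every later time.
Neither smallness nor decay is required. In particular, an undular bore issuing
from a monotone step never dips below the level ahead of it. The proof rests on an
identity that writes the Green's function of the linearized equation as an integral
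of squares. The same identity holds for the Toda lattice.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper addresses a basic question about the \emph{KdV equation}
\begin{equation}
\partial_tu-6u\partial_xu+\partial_x^3u=0.\label{KdV}
\end{equation}
Suppose that one solution lies below another at time zero. Does anything remain of
this order at later times?

Let us recall what is known. If the third derivative in (\ref{KdV}) is dropped or
replaced with a viscous term, then (entropy) solutions stay ordered \cite{Kru}, and
much of the theory is built on this fact. Dispersion destroys it. Already the
fundamental solution $(3t)^{-1/3}\Ai(x/(3t)^{1/3})$ of the linear equation changes
sign infinitely often, and KdV is commonly regarded as having no comparison principle.

Two traces of order are nevertheless classical. The first is spectral. Consider the
\emph{Lax pair}
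\begin{equation}
L=-\partial_x^2+u,\qquad P=-4\partial_x^3+6u\partial_x+3u_x.\label{pair}
\end{equation}
Equation (\ref{KdV}) reads $\partial_tL=[P,L]$, so the spectrum of $L$ is conserved
\cite{Lax}. Hence a deeper well emits faster solitons, and the property $L\ge0$, which
characterizes the range of the Miura map \cite{KPST}, persists in time. These facts do
not compare two solutions at a given $(x,t)$. The second trace is linear:
$\int_x^\infty\Ai>0$ for all $x$, so the linear equation sends positive data to
solutions with positive integrals over right half-lines. A nonlinear version requires
control of the sign for the equation linearized about an \emph{arbitrary} solution.
Gardner, Greene, Kruskal and Miura \cite{GGKM} found that squared eigenfunctions of $L$
yield solutions of that equation, and Sachs \cite{Sachs} used them to solve its Cauchy
problem on decaying backgrounds. The resulting formulas are oscillatory integrals,
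in which no sign is visible.

A concrete test is the \emph{Gurevich--Pitaevskii problem} \cite{GP}, where the initial
profile is a step. An increasing step develops into an undular bore ($-u$ is proportional
to the elevation of the water), and a decreasing one into a rarefaction wave. Their
behavior as $t\to\infty$ has been determined in great detail by the inverse scattering
transform \cite{Khr,EGKT,AELT}. Near the front of the bore the troughs approach the
undisturbed level. Whether they ever fall below it is a question about all times, which
asymptotic formulas cannot decide.

We answer both questions. We have not seen them recorded as formal conjectures, but we
know of no earlier answer, even when one of the two solutions is zero. Our standing
assumption is the following.

\begin{condition}\label{Cond}
$u$ is a real $C^\infty$ function on $\R\times[0,T]$, and $u$ and each of its derivatives
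are bounded there.
\end{condition}

We call such functions \emph{regular} and write $u_0=u(\cdot,0)$. No behavior at
$\pm\infty$ is prescribed. The solutions with data in $H^\infty=\bigcap_m H^m$, with smooth
periodic data \cite{BS}, and with smooth steps as data \cite{Lau} are regular for every $T$.

\begin{theorem}[Main Theorem]\label{Main}
Let $u,v$ be regular solutions of (\ref{KdV}) with $u_0\le v_0$ and $u_0\not\equiv v_0$. Then
\begin{equation}
\int_x^\infty\bigl(v(y,t)-u(y,t)\bigr)\,dy>0\qquad\text{for all }x\in\R,\ 0<t\le T.
\label{order}
\end{equation}
The integral exists as an improper one. It is finite if $v_0-u_0$ is integrable at
$+\infty$ and equals $+\infty$ otherwise.
\end{theorem}

\begin{corollary}\label{Bore}
Let $u$ be a regular solution with $u_0$ monotone and not constant, and let
$c=u_0(+\infty)$. Then for all $x\in\R$ and $0<t\le T$,
\[
u(x,t)<c\ \text{ if $u_0$ is nondecreasing},\qquad
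u(x,t)>c\ \text{ if $u_0$ is nonincreasing}.
\]
\end{corollary}

With non-strict inequalities these statements extend, respectively, to arbitrary $L^2$
data and to the discontinuous step. There is also a version for subsolutions and
supersolutions (Subsection \ref{ext}).

Everything follows from one identity. Let $U(x,t;y,s)$ be the fundamental solution of
the \emph{Lax equation} $\partial_tf=Pf$, and let $V(x,t;y,s)$ be that of the
\emph{linearized equation}
\begin{equation}
\partial_tp-6\partial_x(up)+\partial_x^3p=0.\label{lin}
\end{equation}
Both are real. The response of $\int_x^\infty u(\cdot,t)$ to a change of $u_0$ at the point
$y$ is the \emph{Green's function}
\[
G(x,t;y)=\int_x^\infty V(x',t;y,0)\,dx'.
\]

\begin{theorem}\label{Green}
For every regular solution $u$, all $x,y\in\R$ and $0<t\le T$,
\begin{equation}
G(x,t;y)=48\int_0^t\!\!\int_\R U(x,t;z,s)^2\,U(z,s;y,0)^2\,dz\,ds>0.\label{squares}
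\end{equation}
\end{theorem}

For $u=0$ this is a convolution identity between $\Ai^2$ and $\int_x^\infty\Ai$, which
can be read off their known Laplace transforms \cite{VS}. In general our proof
differentiates in time a two-point functional with the kernel $\sgn(x-x')$. This device
comes from the interaction (bilinear virial) identities of Planchon and Vega \cite{PV};
see Tao \cite{Tao} for a related monotonicity formula for KdV. The operator
$f\partial_x^{-1}f$ that appears in this way is familiar from squared eigenfunction
symmetries \cite{Oev}. The estimates use Kato's exponential weights \cite{Kato}.

In Section \ref{weights} we collect the linear estimates. Theorem \ref{Green} is proved in
Section \ref{green}, and Theorem \ref{Main} and its consequences in Section \ref{main}.
Section \ref{toda} treats the Toda lattice, and Section \ref{concl} lists some open questions.

\section{Linear equations and exponential weights}\label{weights}

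\subsection{Kato's smoothing (\cite{Kato})}
All linear equations that we need have the form
\begin{equation}
\partial_tf=-\gamma\partial_x^3f+a\partial_xf+a_0f,\qquad\gamma>0,\quad a,a_0\text{ regular}.
\label{gen}
\end{equation}
By the energy method, (\ref{gen}) is uniquely solvable in every $H^m$, $m\in\R$, in both
directions of time. Denote its propagator by $\mathcal V(t,s)$. Put $H^m_b=e^{-bx}H^m$, and
for a kernel write
\[
\widetilde{\mathcal V}(x,t;y,s)=e^{b(x-y)}\mathcal V(x,t;y,s).
\]

\begin{proposition}\label{Smooth}
Let $b>0$. For data in $H_b^m$ at time $s$, (\ref{gen}) has a unique solution in
$C([s,T];H^m_b)$. For compactly supported data it coincides with the $H^m$ solution. Moreover,
\begin{equation}
\|\mathcal V(t,s)\|_{H^m_b\to H^{m'}_b}\le C(t-s)^{-(m'-m)/2},\qquad m'\ge m,\ t>s.\label{heat}
\end{equation}
The kernel is smooth for $t>s$, and
\begin{equation}
\int_\R\widetilde{\mathcal V}(x,t;y,s)^2\,dx
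=\frac{1+O((t-s)^{5/12})}{\sqrt{24\pi\gamma b(t-s)}}\label{L2}
\end{equation}
uniformly in $y$. The same holds for the integral in $y$, uniformly in $x$.
\end{proposition}

\begin{proof}
The function $e^{bx}f$ solves (\ref{gen}) with $\partial_x$ replaced by $\partial_x-b$. The leading
part generates the Fourier multiplier $S(t)$ with symbol $e^{-\gamma t(i\xi-b)^3}$, and
\[
\bigl|e^{-\gamma t(i\xi-b)^3}\bigr|=e^{\gamma b^3t-3\gamma bt\xi^2}.
\]
So $S(t)$ obeys the bounds of the heat semigroup. The remaining part $B(t)$ maps $H^m$ to
$H^{m-1}$. Hence Duhamel's formula
\[
\widetilde{\mathcal V}(t,s)=S(t-s)+\int_s^tS(t-\sigma)B(\sigma)\widetilde{\mathcal V}(\sigma,s)\,d\sigma
\]
is a Volterra equation in $H^m$ with a kernel of size $(t-\sigma)^{-1/2}$. This gives existence,
uniqueness, and (\ref{heat}) for $m'<m+1$. For larger $m'$, split $[s,t]$ into equal parts.

For data in $C_c^\infty$ the $H^m$ solution satisfies $\frac d{dt}\int\omega f^2\le C\int\omega f^2$
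with $\omega=e^{2bx}/(1+\varepsilon e^{2bx})$ and $C$ independent of $\varepsilon>0$. It therefore
stays bounded in $H^0_b$, and the two solutions agree. Mollification extends this to all
compactly supported data.

Since $\delta_y$ is bounded in $H^{-2/3}$, (\ref{heat}) gives
$\|\widetilde{\mathcal V}(\sigma,s)\delta_y\|_2\le C(\sigma-s)^{-1/3}$. By Duhamel's formula,
\[
\|\widetilde{\mathcal V}(t,s)\delta_y-S(t-s)\delta_y\|_2\le C(t-s)^{1/6}.
\]
By Plancherel's theorem $\|S(t)\delta_y\|_2^2=e^{2\gamma b^3t}(24\pi\gamma bt)^{-1/2}$, and
(\ref{L2}) follows. The adjoint equation takes the form (\ref{gen}) after $x$ and $t$ are both
reflected. This gives the statement in $y$ and, with (\ref{heat}), the smoothness of the kernel.
\end{proof}

\subsection{The Lax propagator and the Green's function}
Let $u$ be a regular solution. The operator $P$ is skew-symmetric, so its propagator $U(t,s)$ is
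unitary on $L^2$ and $U(t,s)^*=U(s,t)$. The relation $\partial_tL=[P,L]$ gives
\begin{equation}
L(s)U(s,t)=U(s,t)L(t).\label{inter}
\end{equation}
Proposition \ref{Smooth} applies to $U$ with $\gamma=4$. By duality, for $s\le t$ the operators
$U(s,t)$ are uniformly bounded on each $H^m_{-b}$.

The map $p\mapsto\int_x^\infty p$ is bounded from $H^m_b$ to $H^{m+1}_b$. Hence $G(\cdot,\cdot;y)$
is the unique solution in $C([0,T];H^m_b)$, for any $m\le0$, of
\begin{equation}
\mathcal DG:=(\partial_t-6u\partial_x+\partial_x^3)G=0,\qquad G|_{t=0}=1_{(-\infty,y)}.\label{D}
\end{equation}
It is smooth for $t>0$. If $p$ solves (\ref{lin}) with data $\phi\in C_c^\infty$, then
\begin{equation}
\int_\R G(x,t;y)\phi(y)\,dy=\int_x^\infty p(\cdot,t)
=\int_x^\infty\phi+\int_0^t(p_{xx}-6up)(x,s)\,ds.\label{linflux}
\end{equation}

\section{The Green's function as an integral of squares}\label{green}

By translation we may take $y=0$. Put $f(z,s)=U(z,s;0,0)$ and $\tilde f=e^{bz}f$. The idea
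is to extend the integral in (\ref{squares}) off the diagonal:
\begin{equation}
K(x,x',t)=\int_0^t\!\!\int_\R U(x,t;z,s)\,U(x',t;z,s)\,f(z,s)^2\,dz\,ds.\label{K}
\end{equation}

\subsection{Two equations for $K$}
A subscript on $L$ or $P$ indicates the variable in which it acts.

\begin{proposition}\label{Two}
$K$ is continuous on $\R^2\times(0,T]$ and satisfies, in the sense of distributions,
\begin{align}
(\partial_t-P_x-P_{x'})K&=f(x,t)^2\,\delta(x-x'),\label{first}\\
(L_x-L_{x'})K&=-\tfrac1{12}\sgn(x-x')\,f(x,t)f(x',t).\label{second}
\end{align}
\end{proposition}

\begin{proof}
Multiplying (\ref{K}) by $e^{b(x+x')}$ replaces $U,f$ with $\widetilde U,\tilde f$. Let
$t\ge\tau>0$. For $s\ge t/2$ the function $\tilde f$ is bounded, and we apply (\ref{L2}) to
the two factors $\widetilde U$. For $s\le t/2$ these factors are bounded, and we apply
(\ref{L2}) to $\tilde f$. Thus the inner integral converges absolutely and is at most
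$C_\tau\bigl((t-s)^{-1/2}+s^{-1/2}\bigr)$. It is continuous for $0<s<t$, so $K$ is continuous.

It suffices to test the equations on products $\phi(x)\psi(x')$ with real
$\phi,\psi\in C_c^\infty$. Put $g(s)=U(s,t)\phi$ and $h(s)=U(s,t)\psi$. These solve the Lax
equation, are continuous in every $H^m_{-b}$ for $0\le s\le t$, and
\begin{equation}
\langle K,\phi\otimes\psi\rangle=\int_0^t\!\!\int_\R f^2gh\,dz\,ds.\label{tested}
\end{equation}
The inner integral is $O(s^{-1/2})$. Since $\partial_tU(s,t)=-U(s,t)P(t)$, differentiating
(\ref{tested}) in $t$ gives (\ref{first}).

We turn to (\ref{second}). By (\ref{inter}) and (\ref{tested}),
\begin{equation}
\langle K,L\phi\otimes\psi-\phi\otimes L\psi\rangle
=-\int_0^t\!\!\int_\R f^2(g''h-gh'')\,dz\,ds,\label{LK}
\end{equation}
where primes on $f,g,h$ denote $\partial_z$. Introduce the \emph{interaction functional}
\[
A(s)=\iint\sgn(z-z')\,(fg)(z,s)\,(fh)(z',s)\,dz\,dz',\qquad 0<s\le t.
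\]
The products $fg$ and $fh$ are integrable with all derivatives, because $f\in H^m_b$ and
$g,h\in H^m_{-b}$ for all $m$. The Lax equation gives
\[
\partial_s(fg)=-\partial_zj_g,\qquad j_g=4(f''g-f'g'+fg'')-6ufg,
\]
and likewise for $h$. Integrating by parts, we find
\begin{align}
\frac{dA}{ds}&=2\int(j_g\,fh-j_h\,fg)\,dz\nonumber\\
&=8\int\bigl(f^2(g''h-gh'')-ff'(g'h-gh')\bigr)\,dz=12\int f^2(g''h-gh'')\,dz.\label{virial}
\end{align}

We claim that $A(0+)=0$. Put $\tilde g=e^{-bz}g$ and $\tilde h=e^{-bz}h$. By symmetry,
$A(s)=\langle\tilde f(s)\otimes\tilde f(s),\Phi_s\rangle$, where
\[
\Phi_s=\sgn(z-z')\Psi_s,\qquad
\Psi_s=\tfrac12\bigl(\tilde g(z,s)\tilde h(z',s)-\tilde h(z,s)\tilde g(z',s)\bigr).
\]
Since $\Psi_s$ vanishes on the diagonal, $\nabla\Phi_s=\sgn(z-z')\nabla\Psi_s$. Multiplication
by the indicator of a half-plane is bounded on $H^{1/3}(\R^2)$. Hence $s\mapsto\Phi_s$ is
continuous from $[0,t]$ to $H^{4/3}(\R^2)$. On the other hand, $\tilde f(s)\to\delta_0$ in
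$H^{-2/3}(\R)$ as $s\to0$, so $\tilde f(s)\otimes\tilde f(s)\to\delta_{(0,0)}$ in
$H^{-4/3}(\R^2)$. Therefore $A(0+)=\Phi_0(0,0)=0$.

By (\ref{virial}), the right side of (\ref{LK}) now equals $-A(t)/12$. As $g(t)=\phi$ and
$h(t)=\psi$, this is (\ref{second}).
\end{proof}

\subsection{Proof of Theorem \ref{Green}}
Put $\Gamma(x,t)=K(x,x,t)$. We show that $48\,\Gamma$ solves (\ref{D}).

\textbf{Step 1.} \emph{The equation.} Let $x=X+r/2$, $x'=X-r/2$ and $u_\pm=u(X\pm r/2,t)$, and
let $u_\pm'$ denote the values of $u_x$ at the same points. Then
\begin{align*}
-P_x-P_{x'}&=\partial_X^3+12\partial_X\partial_r^2-3(u_++u_-)\partial_X
-6(u_+-u_-)\partial_r-3(u_+'+u_-'),\\
L_x-L_{x'}&=-2\partial_X\partial_r+u_+-u_-.
\end{align*}
Consequently,
\begin{equation}
\partial_t-P_x-P_{x'}+6\,\partial_r\circ(L_x-L_{x'})
=\partial_t+\partial_X^3-3(u_++u_-)\partial_X,\label{cancel}
\end{equation}
and no derivative in $r$ is left. Apply (\ref{cancel}) to $K$ and put
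$F=f(X+r/2,t)f(X-r/2,t)$. By Proposition \ref{Two},
\[
\bigl(\partial_t+\partial_X^3-3(u_++u_-)\partial_X\bigr)K
=F\delta(r)-\tfrac12\partial_r\bigl(F\sgn r\bigr)=-\tfrac12\sgn(r)\,\partial_rF.
\]
The delta functions have cancelled. As $F$ is smooth and even in $r$, the right side is
continuous and vanishes at $r=0$. Test this equation on
$\zeta(X,t)\,\varepsilon^{-1}\eta(r/\varepsilon)$, with $\int\eta=1$, and let $\varepsilon\to0$.
Since $K$ is continuous, we obtain $\mathcal D\Gamma=0$ in distributions on $\R\times(0,T)$.

\textbf{Step 2.} \emph{The initial condition.} For every $b>0$, Tonelli's theorem gives
\[
\int e^{2bx}\Gamma(x,t)\,dx
=\int_0^t\!\!\int\Bigl(\int\widetilde U(x,t;z,s)^2dx\Bigr)\tilde f(z,s)^2\,dz\,ds.
\]
By (\ref{L2}) with $\gamma=4$, this is bounded for $0<t\le T$, and as $t\to0$ it equals
\[
\frac{1+o(1)}{96\pi b}\int_0^t\frac{ds}{\sqrt{s(t-s)}}
=\frac{1+o(1)}{48}\int_{-\infty}^0e^{2bx}dx.
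\]
Since $\Gamma\ge0$, the continuity theorem for moment generating functions \cite{Cur} shows
that $48e^{2x}\Gamma(x,t)\,dx$ converges weakly to $e^{2x}1_{(-\infty,0)}\,dx$. Also, $\Gamma$ is
bounded in $H^{-1}_2$, so by Step 1 it extends to an element of $C([0,T];H_2^{-4})$. Thus
$48\,\Gamma$ solves (\ref{D}), and $48\,\Gamma=G$ by uniqueness. The equality holds at every
point with $t>0$, as both sides are continuous there.

\textbf{Step 3.} \emph{Strict positivity.} We use the theorem of Saut and Scheurer \cite{SS}
(see also \cite[Section 1]{KPV}): a smooth solution of (\ref{gen}) on $\R\times(t_1,t_2)$ that
vanishes on a rectangle $I\times(s_1,s_2)$ vanishes on $\R\times(s_1,s_2)$.

Suppose that $G(x,t;0)=0$. Then $f$ and $g(z,s)=U(x,t;z,s)$ are smooth solutions of the Lax
equation on $\R\times(0,t)$ with $fg\equiv0$. Neither vanishes identically at any time, since the
propagator is invertible on $H^{-1}$. So $g\ne0$ on some rectangle. Then $f$ vanishes on this
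rectangle and hence on a whole strip, which is a contradiction.\qed

\section{The comparison principle}\label{main}

We use the classical fact \cite{BS} that data in $H^\infty$ give a unique global solution in
$H^\infty$. By the conservation laws, for each integer $k\ge0$ the norms $\|u(t)\|_{H^k}$ are
bounded for all $t$ in terms of $\|u_0\|_{H^k}$.

It is convenient to express (\ref{order}) through local quantities. The mass that has crossed
the point $x$ by time $t$ is
\[
M[u](x,t)=\int_0^t(u_{xx}-3u^2)(x,s)\,ds.
\]
For a solution, $\partial_xM[u]=u_0-u(\cdot,t)$. If $v_0-u_0$ is integrable at $+\infty$, put
\[
W[u,v](x,t)=\int_x^\infty(v_0-u_0)+M[v](x,t)-M[u](x,t).
\]
Clearly $W[u,v]=W[u,\hat u]+W[\hat u,v]$ for any third solution $\hat u$ of this kind.

\subsection{Truncation of the data}
Fix $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and let
$\chi_R=\chi(\cdot/R)$.

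\begin{proposition}\label{Trunc}
Let $u$ be a regular solution, let $\phi\in C_c^\infty$ be real, and let $p$ solve (\ref{lin})
with data $\phi$. For $|\varepsilon|\le1$ let $u^{R,\varepsilon}$ be the solution of (\ref{KdV})
with data $\chi_R(u_0+\varepsilon\phi)$. Then for every bounded open interval $I$, $x\in I$ and
$0<t\le T$,
\begin{gather}
\limsup_{R\to\infty}\sup_{0\le s\le T}
\|(u^{R,\varepsilon}-u-\varepsilon p)(s)\|_{L^2(I)}\le C\varepsilon^2,\label{T1}\\
\limsup_{R\to\infty}\Bigl|\varepsilon\!\int_x^\infty\!\!\phi+M[u^{R,\varepsilon}](x,t)-M[u](x,t)
-\varepsilon\!\int\! G(x,t;y)\phi(y)\,dy\Bigr|\le C\varepsilon^2,\label{T2}
\end{gather}
where $C$ depends only on $u,\phi,I,T$.
\end{proposition}

\begin{proof}
The data have $H^k$ norm at most $C_kR^{1/2}$. The rescaled solution
$\lambda^{-2}u^{R,\varepsilon}(x/\lambda,t/\lambda^3)$ with $\lambda=R^{1/3}$ therefore has data
bounded in each $H^k$, uniformly in $R\ge1$. Undoing the scaling, we get for all $t$
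\begin{equation}
\|\partial_x^ku^{R,\varepsilon}\|_2\le C_kR^{1/2+k/3},\qquad
\|u^{R,\varepsilon}\|_\infty\le CR^{2/3}.\label{crude}
\end{equation}
Put $w=u+\varepsilon p$ and $d=u^{R,\varepsilon}-w$. Then $w$ is regular, uniformly in
$\varepsilon$, and
\[
d_t+d_{xxx}=6(wd)_x+6dd_x+3\varepsilon^2(p^2)_x.
\]
Let $\ell=R^{9/10}$, $\omega=\sech(x/\ell)$ and $E(t)=\int d^2\omega\,dx$. Integration by parts gives
\[
E'=\int\Bigl(-3d_x^2\omega'+d^2\omega'''+6d^2(w_x\omega-w\omega')-4d^3\omega'
+6\varepsilon^2d\,(p^2)_x\,\omega\Bigr)dx.
\]
We have $|\omega'|+|\omega'''|\le C\omega/\ell$, and $\|d\|_\infty\le C\ell$ by (\ref{crude}). Hence
\[
E'\le CE+C\varepsilon^4+C\ell^{-1}\|(d\sqrt\omega)_x\|_2^2.
\]
Split the frequencies of $d\sqrt\omega$ at $N=R^{2/5}$. By (\ref{crude}) with $k\le21$,
\[
\|(d\sqrt\omega)_x\|_2^2\le N^2E+N^{-40}\|\partial_x^{21}(d\sqrt\omega)\|_2^2
\le R^{4/5}E+CR^{-1}.
\]
So $E'\le C(E+\varepsilon^4+R^{-1})$. Since $d(x,0)=0$ for $|x|\le R$, we also have
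$E(0)\le C\ell e^{-R/\ell}\to0$. Gronwall's inequality yields (\ref{T1}).

Let $Z(x)$ be the expression inside the absolute value in (\ref{T2}). By (\ref{linflux}),
\[
Z=\int_0^t\bigl(d_{xx}-6wd-3d^2-3\varepsilon^2p^2\bigr)\,ds,
\]
and $Z'=-d(\cdot,t)$ on $I$ for large $R$. Fix $\eta\in C_c^\infty(I)$ with $\int\eta=1$. By
(\ref{T1}), both $|\int Z\eta|$ and $\|Z'\|_{L^1(I)}$ are at most $C\varepsilon^2+o(1)$. Their sum
bounds $\sup_I|Z|$.
\end{proof}

Taking $\varepsilon=0$ shows that a regular solution is determined by its data. This is known
under much weaker assumptions \cite{CKV}.

\subsection{Proof of the main theorem}\label{proof}
\textbf{Step 1.} \emph{Compactly supported data.} Let $u_0,v_0\in C_c^\infty$ and
$\phi=v_0-u_0\ge0$. Let $u^\theta$ be the solution with data $u_0+\theta\phi$, and let $G_\theta$ be
its Green's function. Apply (\ref{T2}) to $u^\theta$. For large $R$ the truncation has no effect,
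so
\[
W[u^\theta,u^{\theta+\varepsilon}](x,t)=\varepsilon\int G_\theta(x,t;y)\phi(y)\,dy+O(\varepsilon^2).
\]
Thus $\theta\mapsto W[u,u^\theta](x,t)$ is differentiable, and its derivative is nonnegative by
Theorem \ref{Green}. Hence $W[u,v]\ge0$.

\textbf{Step 2.} \emph{General data.} Let $v_0-u_0\ge0$ be integrable at $+\infty$. Take
$0\le\phi\in C_c^\infty$ and $0<\varepsilon\le1$ with $\varepsilon\phi\le v_0-u_0$. Let $u^R,v^R$ be
the solutions with data $\chi_Ru_0,\chi_Rv_0$. The data of $u^{R,\varepsilon}$ lie below those of
$v^R$, so Step 1 gives
\[
W[u^R,v^R]\ge W[u^R,u^{R,\varepsilon}].
\]
Let $R\to\infty$. By (\ref{T2}) with $\varepsilon=0$, $M[u^R]\to M[u]$ and $M[v^R]\to M[v]$
pointwise. Applying (\ref{T2}) once more to the right side, we obtain
\begin{equation}
W[u,v](x,t)\ge\varepsilon\int G(x,t;y)\phi(y)\,dy-C\varepsilon^2,\label{quant}
\end{equation}
where $G$ belongs to $u$ and $C$ does not depend on $v$ or $\varepsilon$. As $u_0\not\equiv v_0$, we
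can take $\phi\not\equiv0$. Then $W[u,v](x,t)>0$, by Theorem \ref{Green} and (\ref{quant}) with
small $\varepsilon$.

\textbf{Step 3.} \emph{The improper integral.} For $Y>x$,
\begin{equation}
\int_x^Y(v-u)(\cdot,t)=\int_x^Y(v_0-u_0)+(M[v]-M[u])(x,t)-(M[v]-M[u])(Y,t).\label{balance}
\end{equation}
The functions $M[u],M[v]$ are bounded. So if $v_0-u_0$ is not integrable at $+\infty$, the left
side tends to $+\infty$ with $Y$.

Suppose that it is integrable, and let $Y_n\to+\infty$. By the Arzel\`a--Ascoli theorem, along a
subsequence $u(\cdot+Y_n,\cdot)$ and $v(\cdot+Y_n,\cdot)$ converge locally uniformly, with all
derivatives, to regular solutions. These have the same data and therefore coincide. Hence the
last term in (\ref{balance}) tends to zero, and the integral in (\ref{order}) equals
$W[u,v](x,t)$.\qed

\begin{proof}[Proof of Corollary \ref{Bore}]
The compactness argument of Step 3, applied to $u$ and the constant solution $c$, shows that
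$u(Y,t)\to c$ as $Y\to+\infty$. Let $u_0$ be nondecreasing. For $h>0$ take $v=u(\cdot+h,\cdot)$.
Then $v_0\ge u_0$, the difference is integrable, and by Step 3
\[
W[u,v](x,t)=\int_x^{x+h}\bigl(c-u(y,t)\bigr)\,dy.
\]
Choose a nonzero $\phi\in C_c^\infty$ supported in the set $\{u_0'>0\}$, with $0\le2\phi\le u_0'$.
For small $h$ we have $h\phi\le v_0-u_0$. Use (\ref{quant}) with $\varepsilon=h$, divide by $h$ and
let $h\to0$:
\[
c-u(x,t)\ge\int G(x,t;y)\phi(y)\,dy>0.
\]
If $u_0$ is nonincreasing, argue in the same way with $v=u(\cdot-h,\cdot)$.
\end{proof}

\subsection{Rough data and barriers}\label{ext}
We rely on three known facts.
\begin{itemize}
\item The solution map extends continuously from $L^2$ to $C([0,T];L^2)$ \cite{Bou}.
\item Let $\Theta=c_1\tanh x+c_2$. Data in $\Theta+H^\infty$ give regular solutions, and the flow
extends continuously to $\Theta+H^{-1}$ \cite[Theorems 1.1 and 1.2]{Lau}.
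\item On the Schwartz class $\mathcal S$ the flow is smooth in time and data (see
\cite[Section 1]{KV} and the references there).
\end{itemize}

\begin{corollary}\label{Ext}
\begin{enumerate}
\item If $u_0,v_0\in L^2$ and $u_0\le v_0$, then for all $x$ and $t>0$ the improper integral in
(\ref{order}) exists in $[0,+\infty]$.
\item Let $u_0\in\Theta+L^2$ be monotone, for instance a pure step, and let $c=u_0(+\infty)$. Then
for all $t>0$, in the sense of distributions, $u(\cdot,t)\le c$ if $u_0$ is nondecreasing and
$u(\cdot,t)\ge c$ if it is nonincreasing.
\item Let $u,v\in C^\infty([0,T];\mathcal S)$ be real, with $u_0\le v_0$ and
\[
u_t-6uu_x+u_{xxx}\le0\le v_t-6vv_x+v_{xxx}.
\]
Then $\int_x^\infty(v-u)(\cdot,t)\ge0$ for all $x$ and $0\le t\le T$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) For a solution in $C([0,T];L^2)$, the distribution $M[u](\cdot,t)$ has its derivative in $L^2$
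and so is continuous. Argue as at the end of the proof of Proposition \ref{Trunc}. For two
solutions in a bounded subset of $C([0,T];L^2)$ and every unit interval $I$, this gives
\[
\sup_I|M[u]-M[\hat u]|(\cdot,t)\le C\sup_s\|(u-\hat u)(s)\|_{L^2(I)}.
\]
With $\hat u=0$ we see that $M[u](Y,t)\to0$ as $Y\to+\infty$. By (\ref{balance}), the improper
integral is either $+\infty$ or $W[u,v](x,t)$. In the second case mollify and truncate $u_0$ and
$v_0$ in the same way. This preserves their order, and the corresponding $W$'s converge to
$W[u,v]$. They are nonnegative by Step 1 of Subsection \ref{proof}.

(2) The mollified data are monotone, lie in $\Theta+H^\infty$, and converge to $u_0$ in
$\Theta+L^2$. Apply Corollary \ref{Bore} and pass to the limit.

(3) Fix $x$ and $t$. Let $\Lambda_\tau(q)$ be the integral over $(x,\infty)$, at time $\tau$, of the
solution with data $q\in\mathcal S$. It is nondecreasing in $q$ by Theorem \ref{Main}. By the chain
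rule, $\frac d{ds}\Lambda_{t-s}(v(s))$ is the derivative of $\Lambda_{t-s}$ at $v(s)$ in the
direction $v_t-6vv_x+v_{xxx}\ge0$, so it is nonnegative. The opposite inequality holds for $u$.
Hence
\[
\int_x^\infty v(\cdot,t)\ge\Lambda_t(v_0)\ge\Lambda_t(u_0)\ge\int_x^\infty u(\cdot,t).\qedhere
\]
\end{proof}

\begin{remark}
Neither the integration in (\ref{order}) nor its direction can be dispensed with. For $u=0$ one
has $G(x,t;0)=\int_{x/(3t)^{1/3}}^\infty\Ai$. This function is not monotone in $x$, and it exceeds
$1$ at some points. Take $v_0=\varepsilon\phi$ with $\phi\ge0$ concentrated near $0$ and
$\varepsilon>0$ small. By Proposition \ref{Trunc} and conservation of $\int v$, both $v(x,t)$ and
$\int_{-\infty}^xv(\cdot,t)$ take negative values.
\end{remark}

\section{The Toda lattice}\label{toda}

The same mechanism works for the open \emph{Toda lattice}
\begin{equation}
\dot q_n=p_n,\qquad\dot p_n=a_{n-1}^2-a_n^2,\qquad 1\le n\le N,\label{Toda}
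\end{equation}
where $a_n=e^{(q_n-q_{n+1})/2}$ for $1\le n<N$ and $a_0=a_N=0$. Following Flaschka \cite{Fla},
introduce tridiagonal matrices $L=L^T$ and $P=-P^T$ by
\[
L_{nn}=p_n,\qquad L_{n,n+1}=a_n,\qquad P_{n,n+1}=-a_n/2.
\]
Then $\dot L=[P,L]$. Let $U(t,s)$ be the orthogonal propagator of $\dot f=Pf$.

\begin{theorem}\label{TodaThm}
For every solution of (\ref{Toda}) and all $t>0$,
\begin{equation}
\frac{\partial q_n(t)}{\partial p_m(0)}=\int_0^t\sum_kU_{nk}(t,s)^2\,U_{km}(s,0)^2\,ds>0.\label{TodaId}
\end{equation}
In particular, the matrix $t^{-1}\partial q(t)/\partial p(0)$ is doubly stochastic. Let
$(\hat q,\hat p)$ solve (\ref{Toda}) with continuous forces $F_n(t)$ added to the equations for
$p_n$, and let $\hat q(0)=q(0)$. Then for $1\le r\le\infty$,
\begin{equation}
\|\hat q(t)-q(t)\|_{\ell^r}\le t\,\|\hat p(0)-p(0)\|_{\ell^r}
+\int_0^t(t-s)\|F(s)\|_{\ell^r}\,ds.\label{Lip}
\end{equation}
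If $\hat p(0)\ge p(0)$ and $F\ge0$ componentwise, then $\hat q(t)\ge q(t)$.
\end{theorem}

\begin{proof}
Let $f(t)=U(t,0)e_m$, let $D$ be the diagonal matrix with entries $f_n^2$, and put
\[
K(t)=\int_0^tU(t,s)D(s)U(t,s)^T\,ds,\qquad S_{nk}=\sgn(n-k)f_nf_k.
\]
Then $\dot K=[P,K]+D$. The skew matrix $\dot S-[P,S]$ has zero entries for $|n-k|\ge2$, and its
$(n,n+1)$ entry is $\frac12a_n(f_{n+1}^2-f_n^2)$. That is, $\dot S=[P,S]+\frac12[L,D]$. Thus $2S$
and $[L,K]$ solve the same linear equation and vanish at $t=0$. So $[L,K]=2S$, which is the
analog of (\ref{second}).

Write $w_n=K_{nn}$, $\kappa_n=K_{n,n+1}$ and $\sigma_n=a_{n-1}K_{n-1,n+1}-a_{n+1}K_{n,n+2}$. Our two
equations for $K$ give
\begin{gather*}
\dot w_n=a_{n-1}\kappa_{n-1}-a_n\kappa_n+f_n^2,\qquad
2\dot\kappa_n=a_n(w_n-w_{n+1})+\sigma_n,\\
\sigma_n+(p_n-p_{n+1})\kappa_n-a_n(w_n-w_{n+1})=-2f_nf_{n+1}.
\end{gather*}
Eliminating $\sigma_n$ and using $2\dot a_n=a_n(p_n-p_{n+1})$, we get
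\[
\frac d{dt}(a_n\kappa_n)=a_n^2(w_n-w_{n+1})-a_nf_nf_{n+1}.
\]
Since $\frac d{dt}f_n^2=a_{n-1}f_{n-1}f_n-a_nf_nf_{n+1}$, it follows that
\[
\ddot w_n=a_{n-1}^2(w_{n-1}-w_n)-a_n^2(w_n-w_{n+1}),\qquad w(0)=0,\quad\dot w(0)=e_m.
\]
This is the linearization of (\ref{Toda}), and the identity in (\ref{TodaId}) is proved.

The term $k=n$ has a positive integral. Indeed, it is analytic in $s$, $U_{nn}(t,t)=1$, and
$U_{nm}(s,0)$ has a nonzero Taylor coefficient of order $|n-m|$ at $s=0$. All row and column sums
in (\ref{TodaId}) equal $t$, because $U$ is orthogonal.

Finally, let $Q_\tau(q,p)$ denote the position at time $\tau$ of the solution of (\ref{Toda}) with
data $(q,p)$. Then
\[
\hat q(t)-q(t)=Q_t(q(0),\hat p(0))-Q_t(q(0),p(0))
+\int_0^t\partial_pQ_{t-s}(\hat q(s),\hat p(s))\,F(s)\,ds.
\]
A doubly stochastic matrix preserves order and contracts every $\ell^r$ norm. This gives the
remaining claims.
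\end{proof}

\begin{remark}
The bound (\ref{Lip}) depends neither on $N$ nor on the energy, and it is attained by a Galilean
boost. Linear growth in time of the Jacobian of a closely related flow, with constants depending
on the dimension, was obtained by Deift, Demmel, Li and Tomei \cite{DDLT}.
\end{remark}

\section{Conclusions}\label{concl}

The KdV flow turns the pointwise order of initial data into the order of integrals over right
half-lines, for solutions of any size and at all times. Integrability enters the key identity
(\ref{squares}) only through the Lax pair. No scattering data are used, which is why the behavior
at infinity plays no role. By scaling, the results also hold with any positive coefficient in
front of $\partial_x^3$, so the barriers of Corollary \ref{Ext} are available uniformly in the
small dispersion limit.

Several questions remain. We have proved strict inequality only for regular solutions. We have
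bounded a bore from one side only: the asymptotics of \cite{GP,Khr} suggest that its elevation
never exceeds twice the height of the step, but (\ref{squares}) does not by itself give such a
bound. Finally, the cancellation (\ref{cancel}) is specific to the pair (\ref{pair}), and we do
not know whether (\ref{order}) holds for any nonlinearity that is not quadratic.

\end{document}
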